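\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\bc}{\mathbb C}
\newcommand{\cptwo}{\bc P^2}
\newcommand{\cptwobar}{\smash{\overline{\bc P}^2}}
\newcommand{\cs}{\mathbin\#}
\newcommand{\Br}{\mathrm{Br}}

\begin{document}

\parskip 2pt

\title{The gap between complexity and minimal genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a closed, simply-connected $4$-manifold, the least number of double points of an immersed sphere representing a homology class can exceed the minimal genus of the class by an arbitrarily large amount. This answers a question of Schwartz. The difference is unbounded on the single manifold $\cptwo\cs 12\cptwobar$, and on all sufficiently large blow-ups of any closed, simply-connected symplectic $4$-manifold.
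\end{abstract}

\maketitle

\section{Introduction}

By the Hurewicz theorem, each class $\sigma\in H_2(X)$ in a closed, simply-connected $4$-manifold\footnote{All manifolds and surfaces are smooth and oriented.} $X$ is represented by an immersed sphere. The least number of double points of such a sphere is the complexity $c_\sigma$ of the class. Since a double point can be traded for a handle, $c_\sigma$ is at least the minimal genus $g_\sigma$. Kronheimer and Mrowka's proof of the Thom conjecture \cite{km} shows that the two numbers agree in $\cptwo$. Adjunction inequalities alone do not separate them, because the inequality for immersed spheres, due to Fintushel and Stern \cite{fs}, treats positive double points exactly as the usual inequality treats genus.

Schwartz \cite{schwartz} used $c_\sigma$ to bound the complexity of h-cobordisms, in the sense of Morgan and Szab\'o \cite{ms}, and deduced that manifolds homeomorphic to rational surfaces contain classes with $c_\sigma$ large. She then asked whether $c_\sigma-g_\sigma$ can be arbitrarily large. Our main result shows that it can, even within one rational surface. For an integer $j\geq 1$, we use throughout the even integers
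\begin{equation}\label{numbers}
k=2^j,\qquad d=(8j+5)(2k^2+k),\qquad a=\tfrac12(d+k),\qquad b=\tfrac12(d-k).
\end{equation}
Let $h,e_1,\dots,e_n$ be the standard basis of $H_2(\cptwo\cs n\cptwobar)$.

\begin{theorem}\label{main1}
Fix $n\geq 12$. For each $j\geq1$, the class
$$\sigma=3d\,h-d(e_1+\dots+e_8)-a(e_9+e_{10})-b(e_{11}+e_{12})\in H_2(\cptwo\cs n\cptwobar)$$
has the following properties.
\begin{enumerate}[(i)]
\item Its minimal genus is $g_\sigma=1+\frac12(d-k^2)$.
\item Every immersed sphere representing $\sigma$ has at least $g_\sigma$ positive double points and at least $\frac14k^2-n$ negative double points.
\end{enumerate}
In particular, $c_\sigma-g_\sigma\geq 4^{j-1}-n$.
\end{theorem}

For large $j$ this difference exceeds $g_\sigma/(17\log_2 g_\sigma)$. The surfaces realizing the minimal genus are built near a plane cubic, and the cubic can be replaced by any symplectic surface of positive genus and positive square.

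\begin{theorem}\label{main2}
Let $X$ be a closed, simply-connected symplectic $4$-manifold containing a connected symplectic surface $B$ of genus $g_B\geq1$ and square $\ell\geq1$. Let $1\leq\mu\leq\min(g_B,\ell)$ and $Y=X\cs n\cptwobar$, where $n\geq \ell+3\mu$. For each $j\geq1$ there is a class $\sigma\in H_2(Y)$ of square $-\mu k^2$ with
$$g_\sigma=1+(g_B-1)d+\tfrac12\mu(d-k^2)\qquad\text{and}\qquad c_\sigma\geq g_\sigma+\tfrac14\mu k^2-b_2^-(Y).$$
\end{theorem}

\begin{corollary}\label{main3}
Let $X$ be any closed, simply-connected symplectic $4$-manifold. For every sufficiently large $n$, the function $c_\sigma-g_\sigma$ is unbounded on $H_2(X\cs n\cptwobar)$.
\end{corollary}

If the number of blow-ups is allowed to grow, the difference can be made proportional to the genus.

\begin{corollary}\label{main4}
There are classes $\sigma$ in rational surfaces with $g_\sigma$ arbitrarily large and $c_\sigma\geq\frac{601}{600}\,g_\sigma$.
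\end{corollary}

The corresponding question for knots compares the $4$-dimensional clasp number with the slice genus. There the difference was shown to be unbounded by Daemi and Scaduto \cite{ds}, Juh\'asz and Zemke \cite{jz}, and Feller and Park \cite{fp}. As in the last two papers, we bound the positive and negative double points separately (for closed manifolds, see also Bohr \cite{bohr}). Our two bounds come from the symplectic Thom conjecture, proved by Ozsv\'ath and Szab\'o \cite{os}, and from the inequality of Rokhlin \cite{rokhlin} and Hsiang and Szczarba \cite{hs}. The work lies in finding classes to which both apply: these must be divisible by two, have very negative square, and contain connected symplectic surfaces.

We build the surfaces from factorizations in braid groups, following Rudolph \cite{rudolph}, Moishezon \cite{moishezon}, and Kharlamov and Kulikov \cite{kk}. Branch points of opposite signs are cancelled against a commutator, an idea familiar from the construction of surface bundles in \cite{ekkos}. To make a single commutator suffice, we adapt the displacement trick of Burago, Ivanov and Polterovich \cite{bip}, which was applied to braids by Brandenbursky and K\k{e}dra \cite{bk}.

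\section{Preliminaries}

Let $Y$ be a closed, simply-connected $4$-manifold and let $\sigma\in H_2(Y)$ be non-zero.

\begin{definition}
Immersed spheres are always assumed to have only transverse double points. The \bit{complexity} $c_\sigma$ is the least number of double points, counted without sign, of an immersed sphere representing $\sigma$. The \bit{minimal genus} $g_\sigma$ is the least genus of a connected, embedded surface representing $\sigma$. Symplectic surfaces are always assumed to be embedded.
\end{definition}

We rely on two genus bounds. First, a connected symplectic surface in a closed symplectic $4$-manifold has the least genus among connected, embedded surfaces in its homology class \cite[Theorem 1.1]{os}. No assumption on its square or on $b_2^+$ is needed. Second, if $\sigma$ is divisible by two, then by \cite{hs,rokhlin},
\begin{equation}\label{rhs}
g_\sigma\ \geq\ \left|\tfrac14\sigma^2-\tfrac12\operatorname{sign}(Y)\right|-\tfrac12b_2(Y)\ \geq\ -\tfrac14\sigma^2-b_2^-(Y).
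\end{equation}
The first bound survives connected sum with $\cptwobar$, while the last expression in \eqref{rhs} is unchanged by connected sum with $\cptwo$. As a result, they detect double points of opposite signs.

\begin{proposition}\label{bounds}
Suppose that $Y$ is symplectic, and that $\sigma$ is divisible by two and represented by a connected symplectic surface of genus $g$. Then $g_\sigma=g$. If an immersed sphere representing $\sigma$ has $p$ positive and $q$ negative double points, then
$$p\geq g\qquad\text{and}\qquad q\geq-\tfrac14\sigma^2-b_2^-(Y).$$
\end{proposition}

\begin{proof}
The equality $g_\sigma=g$ is the theorem of \cite{os}. Recall that blowing up at a negative double point removes it without changing the homology class, since the two sheets meet the exceptional sphere with opposite signs. Reversing orientation, a positive double point can be removed by connected sum with $\cptwo$, again without changing the class. A double point of either sign can also be replaced by an annulus, which raises the genus by one.

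Remove the negative double points by blowing up, and replace the positive ones by annuli. This gives a connected, embedded surface of genus $p$ representing $\sigma$ in $Y\cs q\cptwobar$. Symplectic blow-ups can be performed away from the given symplectic surface, so $p\geq g$ by \cite{os}. Exchanging the roles of the two signs gives a connected, embedded surface of genus $q$ representing $\sigma$ in $Y\cs p\cptwo$. Applying \eqref{rhs} in that manifold gives the second inequality.
\end{proof}

\begin{definition}\label{braids}
Let $\Br_m$ be the braid group on $m$ strands, with standard generators $s_1,\dots,s_{m-1}$, identity $1_m$ and positive half twist $\Delta_m$. Words are read from left to right, and $[x,y]=xyx^{-1}y^{-1}$. Write $\beta\oplus\gamma$ for two braids placed side by side. Let $C_{m,n}\in\Br_{m+n}$ be the braid in which the first $m$ strands, kept parallel, cross the last $n$ strands positively. Then
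\begin{equation}\label{cross}
(\beta\oplus\gamma)\,C_{m,n}=C_{m,n}\,(\gamma\oplus\beta)\qquad\text{for }\beta\in\Br_m,\ \gamma\in\Br_n.
\end{equation}
A \bit{band} in $\Br_d$ is a conjugate of $s_1$, and an \bit{$m$-twist} is a conjugate of $\Delta_m^2\oplus 1_{d-m}$. A collection of braids is \bit{transitive} if their permutations generate a transitive group.
\end{definition}

The next proposition is a version of the standard passage from braid factorizations to symplectic surfaces \cite{kk,moishezon}. It holds for any number of strands $d$.

\begin{proposition}\label{surface}
Let $B$ be a connected symplectic surface of genus $g_B$ and square $\ell$ in a closed symplectic $4$-manifold $(X,\omega)$. Suppose that in $\Br_d$,
$$\Delta_d^{2\ell}=[u_1,v_1]\cdots[u_{g_B},v_{g_B}]\,f_1\cdots f_{\nu+R},$$
where $R$ of the factors $f_i$ are bands and the other $\nu$ are twists, on $m_1,\dots,m_\nu$ strands. Suppose also that the braids $u_i,v_i,f_i$ form a transitive collection. Then for some symplectic form on $X\cs\nu\cptwobar$, the class $d[B]-\sum m_ie_i$ is represented by a connected symplectic surface whose genus $g$ satisfies
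$$2g-2=d(2g_B-2)+R.$$
\end{proposition}

\begin{proof}
We first choose the symplectic form. Give $B$ a complex structure compatible with its orientation, and make its symplectic normal bundle $L$ into a holomorphic line bundle. Identify a neighborhood of the zero section with a neighborhood of $B$ in $X$, so that the fibers are tangent to the symplectic normal planes. The complex structure $J$ of $L$ is compatible with $\omega$ along $B$, and so it is tamed by $\omega$ on a small closed disk bundle $U$.

Choose disjoint coordinate disks $D_1,\dots,D_\nu\subset B$, and let $\pi\colon\widetilde X\to X$ be the complex blow-up at their centers. Let $\eta$ be a closed $2$-form on $\widetilde X$ that is positive on the exceptional curves and is supported in the interior of the part of $\pi^{-1}(U)$ lying over these disks. For example, near each center take $i\partial\bar\partial(\chi\log|\zeta|^2)$, where $\zeta\in\bc^2$ is a local coordinate and $\chi$ is a cutoff function; this extends smoothly across the exceptional curve. For a non-zero tangent vector $w$ to $\pi^{-1}(U)$, the number $\pi^*\omega(w,Jw)$ is positive unless $w$ is tangent to an exceptional curve. In that case it is zero and $\eta(w,Jw)>0$. By compactness, $\widetilde\omega=\pi^*\omega+\varepsilon\eta$ tames $J$ on $\pi^{-1}(U)$ for small $\varepsilon>0$. It agrees with $\omega$ elsewhere, so it is symplectic.

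Next we construct a singular surface $S\subset L$ of degree $d$ over $B$. Choose $R+1$ further disjoint disks: one for each band, and one more called $D_0$. Over each disk use holomorphic coordinates $(x,y)$, with $y$ linear on the fibers. Over a neighborhood of each disk, define $S$ to be
\begin{enumerate}
\item $m_i$ distinct lines $y=\alpha x$, together with $d-m_i$ constant sections, over $D_i$ for $1\le i\le\nu$;
\item the curve $y^2=x$, together with $d-2$ constant sections, over the disk of a band;
\item $d$ constant sections over $D_0$.
\end{enumerate}
The constant sections are chosen disjoint from each other and from the remaining sheets. Over the boundary of the disk, the first model traces out an $m_i$-twist and the second a band. Now trivialize $L$ smoothly over the closure of $B-D_0$. A nowhere zero section over $D_0$ has winding number $\ell$ in this trivialization, when $\partial D_0$ is oriented as the boundary of $B-D_0$. So the third model traces out $\Delta_d^{2\ell}$.

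Let $P\subset B$ be the complement of the interiors of all the disks. Its fundamental group is freely generated by $2g_B$ handle loops and by loops around the disks other than $D_0$, taken in any prescribed order. These can be chosen so that $\partial D_0$ is the product of the $g_B$ commutators of handle loops, followed by the loops around the disks. Since $P$ is homotopy equivalent to a graph, there is a map from $P$ to the space of $d$-element subsets of $\bc$ that sends these generators to $u_i,v_i,f_i$. By hypothesis, its restriction to each boundary circle is freely homotopic to the loop traced out by the model. After a homotopy, the map is smooth and agrees with the models near $\partial P$. This defines $S$ over $P$, where it is locally a union of $d$ disjoint smooth sections.

Multiply the fibers of $L$ by a small $\lambda>0$, so that $\lambda S\subset U$, and let $\Sigma\subset\widetilde X$ be the proper transform of $\lambda S$. The blow-ups separate the lines in the first model, so $\Sigma$ is embedded and represents $d[B]-\sum m_ie_i$. Over the disks, $\Sigma$ is $J$-holomorphic and hence symplectic. Over the compact surface $P$ we have $\widetilde\omega=\omega$, and the sheets of $\lambda S$ converge to $B$ in the $C^1$ topology as $\lambda\to0$. Thus $\Sigma$ is symplectic for small $\lambda$.

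Finally, $\Sigma\to B$ is a $d$-fold branched cover with $R$ simple branch points. Transitivity implies that $\Sigma$ is connected, and the Riemann--Hurwitz formula gives its genus.
\end{proof}

The bands in our factorization will come from the following braids.

\begin{definition}\label{W}
For $n\geq1$, let $W_n=(\Delta_n^{-1}\oplus\Delta_n^{-1})\,C_{n,n}\in\Br_{2n}$. In particular, $W_1=s_1$.
\end{definition}

\begin{remark}\label{layered}
Call a braid \bit{layered} if its strands lie at distinct constant heights above the plane of its diagram. Straight-line homotopies within the layers show that such a braid is determined by its permutation and the order of its heights. Our convention is that a crossing is positive when the strand moving to the left is the higher one. Thus $\Delta_n^{-1}$ is the layered braid that reverses the order of the strands, with heights initially decreasing from left to right, and in $C_{n,n}$ the block starting on the right is the higher one. Label $2n$ positions by $-n,\dots,-1,1,\dots,n$. It follows that $W_n$ is the layered braid whose strand starting at $i$ ends at $-i$ and has height $1/i$.
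\end{remark}

\begin{lemma}\label{split}
The braid $W_{n+m}$ is conjugate to $(W_n\oplus1_{2m})\,w$, where
\begin{enumerate}[(a)]
\item $w$ is conjugate to $W_m\oplus1_{2n}$,
\item the permutation of $w$ exchanges the last two blocks of $m$ strands, and
\item $(1_{2n}\oplus\gamma\oplus1_m)\,w=w\,(1_{2n}\oplus1_m\oplus\Delta_m\gamma\Delta_m^{-1})$ for all $\gamma\in\Br_m$.
\end{enumerate}
Consequently $W_n$ is a product of $n$ bands.
\end{lemma}

\begin{proof}
Use the heights from Remark \ref{layered}. Call the strands starting at $|i|\leq m$ inner, and the others outer. The positive inner strands are higher than all of the outer strands, and the negative inner strands are lower than all of them. Keeping these heights, perform four moves.
\begin{enumerate}
\item Slide the $2m$ inner strands, in order, to the far right. Call this braid $\rho$.
\item Reverse the order of the outer strands. This is $W_n\oplus1_{2m}$.
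\item Slide the inner strands back to the middle. This is $\rho^{-1}$, since whether an inner strand passes over or under does not depend on which outer strand it crosses.
\item Reverse the order of the inner strands. This is $1_n\oplus W_m\oplus1_n$.
\end{enumerate}
The composite has the same permutation and heights as $W_{n+m}$, so it equals $W_{n+m}$. Hence
$$\rho^{-1}W_{n+m}\,\rho=(W_n\oplus1_{2m})\,w,\qquad\text{where}\quad w=\rho^{-1}(1_n\oplus W_m\oplus1_n)\,\rho.$$
Parts (a) and (b) follow. In $\rho$, each of the two inner blocks moves as a parallel cable, entirely over or entirely under the strands that it crosses. Therefore
$$(1_n\oplus\gamma\oplus\gamma'\oplus1_n)\,\rho=\rho\,(1_{2n}\oplus\gamma\oplus\gamma')\qquad\text{for }\gamma,\gamma'\in\Br_m.$$
By \eqref{cross} we also have $(\gamma\oplus1_m)W_m=W_m(1_m\oplus\Delta_m\gamma\Delta_m^{-1})$, and together these give (c). The last assertion follows by induction, taking $m=1$.
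\end{proof}

We need the displacement trick of \cite{bip} in the following form. At the cost of one commutator, it spreads the factors of a product over disjoint blocks of strands.

\begin{lemma}\label{spread}
For any $\gamma_1,\dots,\gamma_r\in\Br_M$ there are $z,t\in\Br_{(r+1)M}$ such that
$$(\gamma_1\cdots\gamma_r)\oplus1_{rM}=[z,t^{-1}]\,(1_M\oplus\gamma_1\oplus\dots\oplus\gamma_r),$$
and the permutation of $t$ is a cycle of length $(r+1)M$.
\end{lemma}

\begin{proof}
Divide the strands into blocks of size $M$, numbered $0,\dots,r$. For $\xi\in\Br_M$, let $\xi^{(i)}$ be its copy on block $i$. Put $t=C_{rM,M}\,(s_1\cdots s_{M-1})^{(0)}$. This permutes the blocks cyclically, and its first return map to a block is an $M$-cycle, so its permutation is a single cycle. By \eqref{cross}, $t^{-1}\xi^{(i)}t=\xi^{(i+1)}$ for $0\leq i<r$.

Let $\beta_i=\gamma_{i+1}\cdots\gamma_r$, with $\beta_r=1_M$, and let $z=\beta_0^{(0)}\cdots\beta_{r-1}^{(r-1)}$. Braids on different blocks commute, so
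$$[z,t^{-1}]=z\,(t^{-1}zt)^{-1}=\beta_0^{(0)}\prod_{i=1}^r(\beta_i\beta_{i-1}^{-1})^{(i)}=\beta_0^{(0)}\prod_{i=1}^r(\gamma_i^{-1})^{(i)}.$$
Rearranging gives the stated identity.
\end{proof}

\section{Results}

The idea of the construction is easiest to see for the class in Theorem \ref{main1}, which can be written as $bF+kT$ with
$$F=6h-2(e_1+\dots+e_8)-(e_9+\dots+e_{12}),\qquad T=3h-(e_1+\dots+e_{10}).$$
Here $F^2=F\cdot T=0$ and $T^2=-1$. Over a plane cubic, each of the $b$ copies of $F$ contributes two positive branch points, while the $k$ copies of $T$ together contribute $k(k-1)$ negative ones. When $b$ is large, there are enough sheets to cancel every negative branch point against a positive one, using only the single handle of the cubic. The following proposition carries this out.

\begin{proposition}\label{factor}
For $j\geq1$ and $k,d,a,b$ as in \eqref{numbers}, there is a factorization
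$$\Delta_d^2=[u,v]\,f_1\cdots f_{d-k^2+4}$$
in $\Br_d$ in which two of the $f_i$ are $a$-twists, two are $b$-twists, and the remaining $d-k^2$ are bands. The braids $u,v,f_i$ form a transitive collection.
\end{proposition}

\begin{proof}
Put
$$M=2k^2+k,\qquad r=4j+2,\qquad m=rM.$$
Then $d=M+2m$, $b=k^2+m$ and $a=b+k$.

\smallskip
\noindent\bit{Step 1: Separating off the twists.}
\smallskip

Divide the $d$ strands into blocks of sizes $k,b,b$, and set
$$\tau=\Delta_k^2\oplus1_{2b},\qquad \Theta=1_k\oplus\Delta_b\oplus\Delta_b,\qquad \Lambda=(C_{k,b}C_{b,k})\oplus1_b,\qquad C=1_k\oplus C_{b,b}.$$
The braids $\tau$ and $\Theta$ commute with each other and, by \eqref{cross}, with $\Lambda$ and $C$. A full twist on several blocks is the cable of a full twist, times a full twist inside each block. Applying this to $\Delta_3^2=s_1^2s_2s_1^2s_2$ and to $\Delta_2^2=s_1^2$ gives
$$\Delta_d^2=\tau\,\Theta^2\,\Lambda C\Lambda C\qquad\text{and}\qquad \Delta_a^4\oplus\Delta_b^4=\tau^2\,\Theta^4\Lambda^2.$$
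Since $1_k\oplus W_b=\Theta^{-1}C$, it follows that
\begin{equation}\label{step1}
\Delta_d^2=(\Delta_a^4\oplus\Delta_b^4)\cdot\Lambda^{-1}(1_k\oplus W_b)\Lambda\cdot(\Delta_k^{-2}\oplus W_b).
\end{equation}
The first factor is a product of two $a$-twists and two $b$-twists. The second is a product of $b$ bands, by Lemma \ref{split}. It remains to deal with the third.

\smallskip
\noindent\bit{Step 2: Cancelling the negative twist with $r$ commutators.}
\smallskip

We claim that in $\Br_M$,
\begin{equation}\label{step2}
\Delta_k^{-2}\oplus W_{k^2}=Q\,\gamma_1\cdots\gamma_r,
\end{equation}
where $Q$ is a product of $k$ bands and each $\gamma_i$ is a commutator.

Write $x\sim_i y$ if $y^{-1}x$ is a product of at most $i$ commutators. Conjugate braids satisfy $x\sim_1y$. Conjugates and inverses of commutators are commutators, so these relations can be inverted, and their indices add when they are multiplied or applied in succession. Moreover,
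\begin{equation}\label{parallel}
[x,y]\oplus[x',y']=[x\oplus x',\,y\oplus y'].
\end{equation}
Thus $x\sim_iy$ and $x'\sim_iy'$ imply $x\oplus x'\sim_i y\oplus y'$, with no increase in the index.

By Lemma \ref{split}, $W_{2n}$ is a product of two conjugates of $W_n\oplus1_{2n}$. The same is true of $W_n\oplus W_n$, so $W_{2n}\sim_2W_n\oplus W_n$. Starting from $k^2=2^{2j}$, apply this $2j$ times, each time to all summands at once. We obtain
\begin{equation}\label{halve}
W_{k^2}\sim_{4j}W_1^{\oplus k^2}=O^{\oplus2k},\qquad\text{where}\quad O=s_1s_3\cdots s_{k-1}\in\Br_k.
\end{equation}
Let $E=s_2s_4\cdots s_{k-2}\in\Br_k$, which is trivial if $k=2$. The word $s_1s_2\cdots s_{k-1}$ can be changed into $OE$ by cyclic permutations and by exchanging commuting letters, so the two braids are conjugate. Since $(s_1\cdots s_{k-1})^k=\Delta_k^2$ is central, we have $\Delta_k^2=(OE)^k$. Lemma \ref{spread}, applied to these $2k$ factors in $\Br_k$, gives
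$$\Delta_k^2\oplus1_{2k^2}\sim_1 1_k\oplus(O\oplus E)^{\oplus k}.$$
Inverting this relation and combining it with \eqref{halve} yields
$$\Delta_k^{-2}\oplus W_{k^2}\sim_{4j+1}1_k\oplus(1_k\oplus E^{-1}O)^{\oplus k}.$$
Shifting by one strand shows that $E$ is conjugate in $\Br_k$ to $Os_{k-1}^{-1}$, and so $E^{-1}O\sim_1s_{k-1}$. Hence
$$\Delta_k^{-2}\oplus W_{k^2}\sim_{4j+2}1_k\oplus(1_k\oplus s_{k-1})^{\oplus k}.$$
The right side is a product of $k$ bands, which proves \eqref{step2}.

\smallskip
\noindent\bit{Step 3: Reducing to one commutator.}
\smallskip

Apply Lemma \ref{split} to $W_b=W_{k^2+m}$, and add $k$ trivial strands on the left of the resulting braid $w$. Regard $Q$ as a braid on the first $M$ of the $d$ strands. By \eqref{step2}, the braid $\Delta_k^{-2}\oplus W_b$ is conjugate to
$$Q\,\big((\gamma_1\cdots\gamma_r)\oplus1_{2m}\big)\,w.$$
Here $w$ is a product of $m$ bands. Since $m=rM$, Lemma \ref{spread} applies to the first $M+m$ strands. Together with Lemma \ref{split}(c), it shows that this braid equals
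$$Q\,\big([z,t^{-1}]\oplus1_m\big)\,(1_M\oplus\gamma\oplus1_m)\,w\ =\ Q\,\big([z,t^{-1}]\oplus1_m\big)\,w\,\big(1_{M+m}\oplus\Delta_m\gamma\Delta_m^{-1}\big),$$
where $\gamma=\gamma_1\oplus\dots\oplus\gamma_r\in\Br_m$. By \eqref{parallel}, $\gamma$ is a single commutator, so $\Delta_m\gamma\Delta_m^{-1}=[x,y]$ for some $x,y\in\Br_m$.

Now conjugate so as to move the last factor to the front. It commutes with $Q$, because the two involve disjoint blocks of strands. Using \eqref{parallel} again, we find that $\Delta_k^{-2}\oplus W_b$ is conjugate to
$$Q\,[u,v]\,w,\qquad\text{where}\quad u=z\oplus x,\quad v=t^{-1}\oplus y.$$
The braid $v$ permutes the first $M+m$ strands in a single cycle. By Lemma \ref{split}(b), $w$ carries each of the last $m$ strands to one of these. So $v$ and $w$ are transitive.

Since $\Delta_d^2$ is central, we may conjugate all of \eqref{step1} so that its third factor becomes $Q[u,v]w$, and then permute the factors cyclically so that $[u,v]$ comes first. The other factors are the four twists and $b+k+m=d-k^2$ bands. These include the bands whose product is $w$, so the collection is transitive.
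\end{proof}

\noindent\emph{Proof of Theorem \ref{main2}.}
Multiply together $\mu$ copies of the factorization in Proposition \ref{factor} and $\ell-\mu$ copies of the $d$-twist $\Delta_d^2$. Move the commutators to the front. This replaces the other factors by their conjugates under powers of $[u,v]$, which preserves both their types and transitivity. After inserting $g_B-\mu$ trivial commutators, we have a factorization of $\Delta_d^{2\ell}$ as in Proposition \ref{surface}. It has $R=\mu(d-k^2)$ bands and $\nu=\ell+3\mu$ twists. Of the twists, $\ell-\mu$ are on $d$ strands, $2\mu$ are on $a$ strands, and $2\mu$ are on $b$ strands.

Let $\Sigma$ be the resulting connected symplectic surface. Blowing up $n-\nu$ further points away from $\Sigma$ places it in $Y$. Its genus is $1+(g_B-1)d+\frac12\mu(d-k^2)$. Its class $\sigma=d[B]-\sum m_ie_i$ is divisible by two, since $d$, $a$ and $b$ are even, and
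$$\sigma^2=\ell d^2-(\ell-\mu)d^2-2\mu(a^2+b^2)=-\mu(a-b)^2=-\mu k^2.$$
By Proposition \ref{bounds}, $\Sigma$ realizes $g_\sigma$, and every immersed sphere representing $\sigma$ has at least $g_\sigma$ positive and at least $\frac14\mu k^2-b_2^-(Y)$ negative double points. Adding these bounds completes the proof. \qed

\smallskip
\noindent\emph{Proof of Theorem \ref{main1}.}
Take $X=\cptwo$ and let $B$ be a smooth cubic, so that $[B]=3h$, $\ell=9$ and $g_B=\mu=1$. The class constructed above has eight multiplicities equal to $d$, two equal to $a$ and two equal to $b$, and so it is the class in the statement. As $b_2^-(Y)=n$, both (i) and (ii) were established in the previous proof. \qed

\smallskip
\noindent\emph{Proof of Corollary \ref{main3}.}
Perturb and rescale the symplectic form $\omega$ so that its class is integral. By Donaldson \cite{donaldson}, for all large $N$ the Poincar\'e dual of $N[\omega]$ is represented by a connected symplectic surface $B$. Its square $\ell$ is positive, and by the adjunction formula so is its genus when $N$ is large. Fix any $n\geq\ell+3$, apply Theorem \ref{main2} with $\mu=1$, and let $j\to\infty$. \qed

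\smallskip
\noindent\emph{Proof of Corollary \ref{main4}.}
Let $B\subset\cptwo$ be a smooth curve of degree $N\geq3$. Then $g_B=\frac12(N-1)(N-2)$ and $\ell=N^2$, so $g_B\leq\ell\leq9g_B$. Apply Theorem \ref{main2} with $\mu=g_B$, $n=12g_B$ and $j=4$, for which $k=16$ and $d=19536$. The resulting class has
$$g_\sigma=29176\,g_B-19535\qquad\text{and}\qquad c_\sigma-g_\sigma\geq 64g_B-12g_B>\tfrac1{600}\,g_\sigma.$$
Now let $N\to\infty$. \qed

\begin{remark*}
The form $\widetilde\omega$ in the proof of Proposition \ref{surface} depends on the factorization only through the number of twists. So the surfaces of square $-4^j$ constructed in $\cptwo\cs12\cptwobar$ are all symplectic for one form. Whether the squares of symplectic surfaces in a given manifold are bounded below was asked in \cite{dlw}, and a bound for rational and ruled manifolds is stated in the preprint \cite[Theorem 1.1]{dorfmeister}. Our examples are incompatible with that statement. The results above do not require the form to be independent of $j$.
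\end{remark*}

\noindent\bit{Question.} Each of the two lower bounds in Proposition \ref{bounds} is also a lower bound for $g_\sigma$, so our method can never show that $c_\sigma>2g_\sigma$. Is the ratio $c_\sigma/g_\sigma$ bounded among classes of positive minimal genus in closed, simply-connected $4$-manifolds?

\begin{thebibliography}{99}

\bibitem{bohr} C. Bohr, \emph{Immersions of surfaces in almost complex $4$-manifolds}, Proc. Amer. Math. Soc. \textbf{130} (2002).

\bibitem{bk} M. Brandenbursky and J. K\k{e}dra, \emph{Concordance group and stable commutator length in braid groups}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{bip} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008).

\bibitem{ds} A. Daemi and C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the $4$-dimensional clasp number}, J. Eur. Math. Soc. \textbf{26} (2024).

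\bibitem{donaldson} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996).

\bibitem{dorfmeister} J. G. Dorfmeister, \emph{Bounded negativity and symplectic $4$-manifolds}, arXiv:1601.01202.

\bibitem{dlw} J. G. Dorfmeister, T.-J. Li and W. Wu, \emph{Stability and existence of surfaces in symplectic $4$-manifolds with $b^+=1$}, J. Reine Angew. Math. \textbf{742} (2018).

\bibitem{ekkos} H. Endo, M. Korkmaz, D. Kotschick, B. Ozbagci and A. Stipsicz, \emph{Commutators, Lefschetz fibrations and the signatures of surface bundles}, Topology \textbf{41} (2002).

\bibitem{fp} P. Feller and J. Park, \emph{A note on the four-dimensional clasp number of knots}, Math. Proc. Cambridge Philos. Soc. \textbf{173} (2022).

\bibitem{fs} R. Fintushel and R. Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

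\bibitem{hs} W. C. Hsiang and R. H. Szczarba, \emph{On embedding surfaces in four-manifolds}, Proc. Sympos. Pure Math. \textbf{22} (1971).

\bibitem{jz} A. Juh\'asz and I. Zemke, \emph{New Heegaard Floer slice genus and clasp number bounds}, arXiv:2007.07106.

\bibitem{kk} V. Kharlamov and Vik. S. Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. \textbf{67} (2003).

\bibitem{km} P. Kronheimer and T. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{moishezon} B. Moishezon, \emph{The arithmetic of braids and a statement of Chisini}, Contemp. Math. \textbf{164} (1994).

\bibitem{ms} J. Morgan and Z. Szab\'o, \emph{Complexity of $4$-dimensional h-cobordisms}, Invent. Math. \textbf{136} (1999).

\bibitem{os} P. Ozsv\'ath and Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000).

\bibitem{rokhlin} V. A. Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971).

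\bibitem{rudolph} L. Rudolph, \emph{Algebraic functions and closed braids}, Topology \textbf{22} (1983).

\bibitem{schwartz} H. R. Schwartz, \emph{A note on the complexity of h-cobordisms}, arXiv:1811.02753.

\end{thebibliography}

\end{document}
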